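# Simplicity of the Lyapunov spectrum for systems of hard balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Simányi, a gas of elastic hard balls on a torus has no vanishing Lyapunov exponents other than those forced by its symmetries. We prove that its nonzero exponents are pairwise distinct. This holds for any number of balls, in every dimension $d\ge2$, for arbitrary masses, and for every radius $r<1/4$ that lets the balls move freely around the torus.

## 1. Introduction

The gas of hard balls is the basic mechanical model of molecular chaos. Its Lyapunov exponents have long been studied in ergodic theory [SC, SS1, S2] and in statistical physics [PH, WB, EFPZ]. In this model, $N\ge2$ balls of radius $r$ and masses $m_1,\dots,m_N$ move on $\mathbb R^d/\mathbb Z^d$ and collide elastically. Fix the energy, set the total momentum to zero, and factor out translations. The map $T$ from one collision to the next is then symplectic, acts in dimension $2n$ with $n=d(N-1)-1$, and preserves the Liouville probability $\mu$. Its Lyapunov exponents, the exponential growth rates of the singular values of $DT^m$, have the form
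$$\lambda_1\ge\dots\ge\lambda_n\ge-\lambda_n\ge\dots\ge-\lambda_1 .$$

Positivity of these numbers is well understood. The inequality $\lambda_n>0$ is due to Sinai and Chernov [SC] for two balls, to Simányi and Szász [SS1] for almost all parameters, and to Simányi [S2] in general. Ergodicity was established in [S3, S4].

Their multiplicities are a more delicate matter. Posch and Hirschl [PH] found numerically that the small exponents of a large gas are arranged in steps of apparently equal values. These steps, and the associated *Lyapunov modes*, were attributed to the continuous symmetries of the gas [WB]. Eckmann, Forster, Posch and Zabey [EFPZ] classified them for many disks, finding multiplicities $2$, $4$ and $8$. To our knowledge, it had not been decided for any $N\ge3$ whether the spectrum is simple.

Rigorous criteria for simplicity began with independent random matrices [GR, GM]. They were extended to locally constant or fiber-bunched cocycles over hyperbolic systems in [BV, AV]. Without bunching, Viana [V] and Bessa, Bochi, Cambrainha, Matheus, Varandas and Xu [BBCMVX] proved that typical cocycles have a positive exponent. In these two papers, equality of exponents produces a projective measure that is invariant along homoclinic loops, and a perturbation makes the group of loops too large to preserve it. None of these results applies to hard balls, where the cocycle is unbounded and cannot be perturbed. For open billiards, examples with distinct top exponents were recently given in [AS].

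In this paper we prove that the spectrum of the hard ball gas is simple, with no exceptional masses or radii. In particular, the steps seen in simulations are not exact degeneracies.

We use the scheme of [V, BBCMVX], with loops supplied by the singularities. Near a grazing collision, one past is joined to one future by two orbits: one misses the obstacle and the other bounces off it. Their derivatives differ by a very large symplectic transvection. Exploiting this takes two tools. The first turns a multiple exponent into an invariant subbundle that is analytic along both stable and unstable leaves, with no bunching assumption. The second shows that almost every grazing orbit lies on a typical stable leaf and on a typical unstable leaf.

## 2. Precise setting

We describe the gas as a billiard, list the known results that we use, and state the theorem. See [KSS, S3] for background.

### 2.1. The billiard

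Give $\mathbb E=\{q\in(\mathbb R^d)^N:\sum m_iq_i=0\}$ the inner product $\sum m_i\langle q_i,q_i'\rangle$. For $i<j$ and $a\in\mathbb Z^d$, the overlap condition $|q_i-q_j-a|<2r$ defines a *cylinder*
$$C=\{q\in\mathbb E:|Pq-c|<R\}.$$
Here $P$ is the orthogonal projection onto the $d$-dimensional space $L_{ij}=\{q:q_l=0\text{ for }l\ne i,j\}$. The number $R$ depends only on the pair, and $c$ runs through a lattice of $L_{ij}$. Let $\mathcal Q$ be the complement of the closed cylinders. The gas is the billiard flow on $\mathcal P=\mathcal Q\times S^n$, taken modulo a lattice of translations. We assume:
$$r<1/4\quad\text{and}\quad\mathcal Q\text{ is connected.}\tag{2.1}$$
This holds, for instance, if $2Nr<1$. In that case no chain of touching balls winds around the torus, so clusters can be dilated, and $\mathcal Q$ has the same homotopy type as for $r=0$.

Under (2.1), the boundaries of two cylinders are disjoint or meet transversally along an *edge*. An orbit is *singular* if it has a tangential collision, or simultaneous collisions of two pairs with a common ball. Otherwise it is *regular*. Simultaneous collisions of disjoint pairs do not affect the smoothness of the flow.

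Let $\mathcal M$ be the $2n$-dimensional symplectic manifold of oriented lines in $\mathbb E$. We regard $T$ as sending each free flight to the next one. Locally it is a map of $\mathcal M$, and $\mu$ is the symplectic volume. A *section* is a small open set of points $(q,v)\in\mathcal P$ with $q$ in a hyperplane transverse to $v$. It is identified with an open subset of $\mathcal M$.

### 2.2. Fronts and sufficiency

A tangent vector to $\mathcal M$ is a Jacobi field $\xi=(\delta q,\delta v)$ with both components orthogonal to $v$. Put $p(\xi)=|\delta q|$ and $Q(\xi)=\langle\delta q,\delta v\rangle$. In free flight,
$$(p^2)'=2Q,\qquad Q'=|\delta v|^2.\tag{2.2}$$
At a collision with unit normal $\mathbf n$, let $\gamma=\langle v^+,\mathbf n\rangle$ and let $\iota$ be the reflection. The collision point varies by $a=\delta q^\pm+\delta t\,v^\pm$, and the normal by $\delta\mathbf n=Pa/R$. We have
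$$p^+=p^-,\qquad Q^+-Q^-=2\gamma R|\delta\mathbf n|^2,\qquad|\delta v^+-\iota\,\delta v^-|\le4|\delta\mathbf n|.\tag{2.3}$$

A *front* is the family of rays of a function $\Theta$ with $|\nabla\Theta|=1$ and $B=D^2\Theta\ge0$. Its Jacobi fields satisfy $\delta v=B\,\delta q$, so $p$ and $Q$ are nondecreasing in time. At time $\tau$ after a collision, $B\le1/\tau$. Unstable leaves are fronts.

Call it an *event* when a line is tangent to a cylinder or meets an edge. Such lines form hypersurfaces $\{\Psi=0\}$ of $\mathcal M$, where $\Psi$ is the signed distance to the cylinder or the edge. If the event occurs at time $t$, then for some unit vector $\mathbf n\perp v$,
$$d\Psi(\xi)=\langle\mathbf n,\delta q+t\,\delta v\rangle,\qquad X_\Psi=(t\mathbf n,-\mathbf n),\qquad Q(X_\Psi)=-t.\tag{2.4}$$
Here $X_\Psi$ denotes the Hamiltonian vector field.

A regular orbit segment is *sufficient* if no nonzero Jacobi field has $\delta v\equiv0$ along it. It is *rich* if the nearby segments are sufficient outside a nowhere dense semialgebraic set. The pairs that collide along a rich segment form a connected graph on the $N$ balls. A point or half-orbit is sufficient, or rich, if it has such a segment.

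### 2.3. Known results

A set is *slim* if it is covered by countably many closed null sets of topological codimension at least two. A measurable subset of an open set $\Omega\subset\mathcal P$ is *saturated* if its indicator is a.e. constant on each connected piece in $\Omega$ of almost every weak stable and weak unstable leaf.

For $N\ge3$ put $\mathcal Z=\emptyset$. For $N=2$, let $\mathcal Z$ be the set of $(q,v)$ whose line lies in a rational hyperplane that misses all cylinders. This set is closed and null, and involves finitely many hyperplane directions.

We use the following results from the solution of the Boltzmann–Sinai ergodic hypothesis.

* **(H1)** The map $T$ is ergodic and $\lambda_n>0$ [SC, S2, S3, S4].
* **(H2)** *Chernov–Sinai Ansatz.* For almost every singular collision, with respect to the volume of its hypersurface, the preceding half-orbit is regular and sufficient. The same holds for the following half-orbit [S4].
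* **(H3)** *Zig-zag lemma.* A saturated set is null or conull in a neighborhood of each regular sufficient point [KSS, §3], [BCST].
* **(H4)** Outside $\mathcal Z$ and a slim set, every regular point is rich [S1, Theorem 5.1], [S2, Corollary 3.24]; see also [S3, §2]. For $N=2$ this is elementary.

### 2.4. Statement of the results

**Theorem A.** *Let $N\ge2$ and $d\ge2$, let the masses be arbitrary, and assume (2.1). Then*
$$\lambda_1>\lambda_2>\dots>\lambda_n>0 .$$

The exponents of the flow are the $\lambda_i$ divided by the mean free time. The $2d+2$ directions removed by the reductions grow at most linearly. Therefore:

**Corollary 2.1.** *In the full $2dN$-dimensional phase space, at almost every point, the exponent $0$ has multiplicity $2d+2$ and every other exponent has multiplicity one.*

## 3. Proofs

Subsections 3.1–3.3 show that a multiple exponent produces a nontrivial invariant subbundle that is analytic along both families of leaves. Subsections 3.4 and 3.5 describe how leaves cross hypersurfaces. In Subsection 3.6 we find symmetries of the subbundle, and in Subsection 3.7 we show that there are too many of them.

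### 3.1. Analyticity along leaves

Let $E$ be the bundle over $\mathcal M$ associated with a finite-dimensional representation of $\mathrm{Sp}(2n,\mathbb R)$, or a jet bundle of such a bundle. Then $T$ acts on $E$ by a cocycle $A$. Invariant subbundles are measurable and defined almost everywhere. By (H1) they have constant rank.

We use charts of $\mathcal M$ obtained from a fixed one by Euclidean motions. The branches of $T$ and their boundaries are algebraic of bounded degree. The free flight is integrable, and the number of cylinders within a given distance grows polynomially. Hence $T^{\pm1}$ extends holomorphically, with bounded image, to a complex ball about $x$ whose radius is log-integrable. On slightly smaller balls, $\sup\|A^{\pm1}\|$ is log-integrable. Pesin theory [KS], with the graph transform applied to holomorphic graphs [R], gives the following.

* **(P1)** Almost every $x$ has a complex unstable disc $\mathcal D_x=\varphi_x(\mathbb B)$ inside this ball. Here $\mathbb B\subset\mathbb C^n$ is the unit ball, $\varphi_x(0)=x$, and $T^{-1}\mathcal D_{Tx}\subset\varphi_x(\theta\mathbb B)$ for a constant $\theta<1$.
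* **(P2)** The stable and unstable laminations are absolutely continuous, with positive smooth conditional densities. There is a measurable partition $\zeta$ such that $T^{-m}\zeta$ increases to the partition into points and $\zeta(x)$ is a relatively compact neighborhood of $x$ in its unstable leaf.
* **(P3)** The spaces $E^u$ and $E^s$ are Hölder continuous on Pesin sets.

For (P3), take $x,y$ in a Pesin set with $|x-y|\le e^{-Cm}$ and $C$ large. Cauchy's estimates give $\|DT^{-m}(x)-DT^{-m}(y)\|\le1$. So a unit vector of $E^u(x)$ has an exponentially small component along $E^s(y)$.

The *unstable leaf* of $x$ is the largest connected piece through $x$ that can be obtained from the real discs at $T^{-m}x$ by flowing forward without meeting a singularity.

An invariant subbundle is *u-analytic* if, for a.e. $x$, it agrees a.e. on a neighborhood of $x$ in its unstable leaf with an analytic subbundle. It is then analytic on the whole leaf. Indeed, compact pieces of the leaf shrink under $T^{-m}$, while $T^{-m}x$ returns to a set where these neighborhoods have uniform size. The same applies to any invariant section of a natural bundle. We define *s-analytic* symmetrically, and *bi-analytic* means both.

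Given an invariant subbundle $S$, let $S^u(x)$ be the set of values at $x$ of germs of analytic sections along the unstable leaf that lie in $S$ almost everywhere. This family is measurable and invariant. Germs whose values form a basis of $S^u(x)$ also span $S^u$ at almost all nearby points of the leaf, because the rank is constant. So $S^u$ is a u-analytic subbundle of $S$. Define $S^s$ in the same way.

### 3.2. Holonomies

We use the following theorem of Ledrappier [L]. Let $\Phi$ be an invertible ergodic map, and let $\mathcal B$ be a generating $\sigma$-algebra with $\Phi^{-1}\mathcal B\subset\mathcal B$. Suppose that a log-integrable $\mathcal B$-measurable cocycle has a single exponent. Then every invariant measure on its projective bundle has $\mathcal B$-measurable conditional measures.

**Lemma 3.1.** *Every invariant subbundle $U$ of the top Oseledets space $F$ of $E$ is u-analytic.*

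*Proof.* Passing to an exterior power, we may assume that $U$ is a line. Let $\lambda$ be the top exponent. As in [V], for $y\in\mathcal D_x$ put
$$H_{x,y}=\lim_{m\to\infty}A^m(T^{-m}y)\,A^{-m}(x)|_{F(x)} .$$
The matrices $A(T^{-m}y)$ and $A(T^{-m}x)$ are exponentially close. Using a Lyapunov norm, we get $\|A^m(T^{-m}y)\|\le Ce^{(\lambda+\varepsilon)m}$ uniformly in $y$. Also $\|A^{-m}(x)|_F\|\le Ce^{-(\lambda-\varepsilon)m}$. Successive terms therefore differ by an exponentially small amount, and the limit is holomorphic in $y$. For typical $y$ it maps $F(x)$ onto $F(y)$. These maps are equivariant and satisfy $H_{y,z}H_{x,y}=H_{x,z}$.

Use $H$ to trivialize $F$ over each atom of $\zeta$. Let $Y$ be a union of atoms, of positive measure, on which the trivializations and their inverses are uniformly bounded. Over the first return of $T^{-1}$ to $Y$, the trivialized cocycle is log-integrable, is constant on atoms, and has a single exponent. By Ledrappier's theorem, $U(y)=H_{x,y}U(x)$ for almost all $x,y$ in the same atom of $Y$. Invariance gives the conclusion almost everywhere. ∎

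**Proposition 3.2.** *Suppose that some exponent of $T$ is multiple. Then, for some irreducible representation, there are invariant subbundles $0\ne U\subset S\ne E$ such that $U$ is u-analytic and $S$ is s-analytic.*

*Proof.* Let $O$ be the Oseledets space of a multiple positive exponent. Choose an invariant family of probabilities on the projectivization of $O$. As in [BBCMVX], we apply Furstenberg's dichotomy for projective measures [Z, §3.2].

If these measures charge no proper subspace, they determine an invariant conformal structure, hence an invariant line in $\mathrm{Sym}^2O$. Otherwise, consider the charged subspaces of least dimension, and among them those of largest mass. They form a finite invariant family, with $\kappa$ members say. Their $\kappa$-th symmetric powers span a proper subspace of $\mathrm{Sym}^\kappa O$, because a product of $\kappa$ linear forms vanishes on their union. In both cases some $\mathrm{Sym}^\kappa O$ has a proper nonzero invariant subbundle.

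Let $l$ be the total multiplicity of the larger exponents. Take the irreducible representation whose highest weight is $\kappa$ times the $(l+1)$-st fundamental weight. Its top Oseledets space is $\mathrm{Sym}^\kappa O$ tensored with a line, so it has a proper nonzero invariant subbundle $U$. Let $S$ be the sum of $U$ and the other Oseledets spaces. Lemma 3.1 applies to $U$. With time reversed, it applies to the annihilator of $S$ in $E^*$. ∎

### 3.3. Bi-analytic subbundles

From now on all bundles are complexified. The first lemma says that a section which nearly lies in $S$ nearly lies in $S^u$.

**Lemma 3.3.** *There is $a=a(E)$ with the following property. Let $S$ be an invariant subbundle, let $\mu(\Lambda)>0$, and let $\kappa>0$. For a.e. $y\in\Lambda$ and all small $\delta$, every holomorphic section $\psi$ on the complex ball $B(y,\delta)$ such that*
$$|\psi|\le1,\qquad\operatorname{dist}(\psi,S)\le\delta^\kappa\ \text{ on }\Lambda\cap B(y,\delta)$$
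*satisfies $\operatorname{dist}(\psi(y),S^u(y))\le\delta^{\kappa-a}$.*

*Proof.* Let $\mathcal H_x$ be the Banach space of sections over $\mathcal D_x$ that are holomorphic and continuous up to the boundary. By (P1), pushing forward defines compact injective operators $\mathcal H_x\to\mathcal H_{Tx}$. Fix $b$ larger than the mean of $\log^+\sup\|A^{\pm1}\|$.

Given $\chi>0$, the multiplicative ergodic theorem [LL] provides finite-dimensional invariant subspaces $\mathcal F_x\subset\mathcal H_x$. The $m$-th image of any unit vector of $\mathcal H_x$ lies within $C(x)e^{-\chi m}$ of $\mathcal F_{T^mx}$.

Let $\mu_x$ be the conditional measure on $\zeta(x)$. Let $\mathcal K_x\subset\mathcal F_x$ consist of the sections that lie in $S$ at $\mu_x$-a.e. point of $\mathcal D_x$. Their values at $x$ belong to $S^u(x)$. The unit sphere of $\mathcal F_x/\mathcal K_x$ is compact, so there is $\eta(x)>0$ such that
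$$\mu_x\{\operatorname{dist}(\psi',S)\ge\eta(x)\operatorname{dist}(\psi',\mathcal K_x)\}\ge\eta(x)\quad\text{for all }\psi'\in\mathcal F_x .\tag{3.1}$$
Let $Y$ be a set of positive measure on which $C(x)$ and $1/\eta(x)$ are bounded.

Put $m_1=\lceil\log\delta/\log\theta\rceil+1$. For $m\ge m_1$, the push-forward $\psi_m$ of $\psi$ belongs to $\mathcal H_{T^my}$ and has norm at most $e^{bm}$. If $\delta$ is small, the orbit of $y$ visits $Y$ at some time in $[m_1,2m_1]$ and at some time $m\in[3m_1,4m_1]$. Put $z=T^my$. If $\chi$ is large in terms of $\kappa$, then $\psi_m$ is within $\delta^\kappa$ of some $\psi'\in\mathcal F_z$.

On $T^m\Lambda\cap\mathcal D_z$ we have $\operatorname{dist}(\psi',S)\le2e^{bm}\delta^\kappa$. By martingale convergence, $\mu_z(T^m\Lambda)=\mu(\Lambda\mid T^{-m}\zeta)(y)$ tends to $1$. So (3.1) gives $\operatorname{dist}(\psi',\mathcal K_z)\le Ce^{bm}\delta^\kappa$. Evaluating at $z$ and pulling back, we obtain
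$$\operatorname{dist}(\psi(y),S^u(y))\le Ce^{2bm}\delta^\kappa .$$
Thus $a=1+8b/|\log\theta|$ works. ∎

The next two proofs share a local picture. Given finitely many u-analytic or s-analytic subbundles, choose a compact Pesin set $\Lambda$ on which the complex local leaves and the holomorphic extensions of these subbundles have uniform size and vary continuously. We may assume that $\Lambda$ is the support of $\mu|_\Lambda$. Suppose that an inclusion between a u-analytic and an s-analytic subbundle holds almost everywhere. By (P2) and continuity, it holds at *every* intersection of local leaves of nearby points of $\Lambda$.

Let $x$ be a density point of $\Lambda$. Take coordinates $(u,s)$ along $E^u(x)\oplus E^s(x)$, scaled so that $B(x,\delta)$ becomes $\{|u|,|s|\le1\}$. Put $\rho=\delta^{-\beta/3}$, where $\beta\le1$ is the exponent in (P3). By a *leaf* we now mean a local leaf through $\Lambda\cap B(x,\delta)$. Each unstable leaf is a graph $s=s_0+O(1/\rho)$ over the complex ball $|u|\le\rho$. The heights $s_0$ become dense in the real unit ball as $\delta\to0$. The same holds for stable leaves.

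A set of *$K$-nodes* is a set of $\binom{K+n}{n}$ points of the unit ball on which polynomial interpolation of degree $K$ is uniquely solvable. We can choose leaves whose heights tend to given nodes. Cauchy's estimate and interpolation give:

$(*)$ Suppose that a holomorphic function on a leaf is $O(\rho^K)$, and is $O(\rho^{-j-1})$ at points tending to a set of $(K+j)$-nodes. Then it is $O(\rho^{-j-1})$ on the *central part* $|u|,|s|\le2$ of the leaf.

**Proposition 3.4.** *Let $0\ne U\subset S$ be invariant, with $U$ u-analytic and $S$ s-analytic. Then $S$ contains a nonzero bi-analytic invariant subbundle.*

*Proof.* The sequence $S\supset S^u\supset(S^u)^s\supset\cdots$ reaches a bi-analytic subbundle $V$ after at most $e=\operatorname{rank}E$ steps. We must show that $V\ne0$. Fix $\kappa>e(a+1)+1$, and fix $j$ with $\rho^{-j}\le\delta^\kappa$.

Consider the polynomial sections $\psi$ of degree at most $K$ in $u$ and at most $K$ in $s$. They form a space of dimension $e\binom{K+n}{n}^2$. Choose unstable leaves at a set of $(K+j)$-nodes. On each of them, require $\psi$ modulo $U$ to vanish to order $K+j+1$ at $u=0$. This amounts to at most $(e-1)\binom{K+j+n}{n}^2$ linear conditions. If $K$ is large, independently of $\delta$, there is a nonzero solution. Normalize its supremum on $B(x,2\delta)$ to be $1$.

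On every leaf, $\psi=O(\rho^K)$. By the Schwarz lemma, $\operatorname{dist}(\psi,U)=O(\rho^{-j-1})$ on the central parts of the chosen leaves. Since $U\subset S$ at the intersections, $(*)$ applies to $\psi$ modulo $S$ on every stable leaf. Hence $\operatorname{dist}(\psi,S)\le\delta^\kappa$ on $\Lambda\cap B(x,\delta)$ for all small $\delta$.

Now apply Lemma 3.3 and its stable version alternately. At each step, halve the radius and pass to a subset of positive measure on which the threshold for $\delta$ is uniform. These subsets do not depend on $x$ or $\delta$. We end with a set $\Lambda'\subset\Lambda$ of positive measure such that $\operatorname{dist}(\psi,V)\le\delta$ on $\Lambda'\cap B(x,2^{-e}\delta)$.

Take $x$ to be a density point of $\Lambda'$. Normalized polynomials of bounded degree cannot tend to zero on most of a fixed ball. So $V\ne0$. ∎

The next statement is a version of Journé's lemma [J]; compare [dlL] for the nonuniform setting.

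**Proposition 3.5.** *A bi-analytic invariant subbundle $V$ has approximate derivatives of all orders almost everywhere. Its jets are analytic along almost every stable and unstable leaf, and their derivatives along the leaf are given by the higher jets.*

*Proof.* Let $g$ be a function on the union of the leaves that is holomorphic and $O(\rho^K)$ on each leaf, and bounded on the central parts. Choose stable and unstable leaves at $K$-nodes. Interpolate $g$ at their intersections by a polynomial $\pi$ of degree at most $K$ in each of $u$ and $s$. Its coefficients are bounded.

Apply $(*)$ with $j=0$, first on the chosen unstable leaves, then on all stable leaves, and then on all unstable leaves. This gives $g-\pi=O(1/\rho)$ on all central parts. So $\rho(g-\pi)$ satisfies the same hypotheses as $g$, with $K+1$ in place of $K$.

Start with a Grassmannian coordinate $g$ of $V$ and iterate. For each $\kappa$ we obtain polynomials $\pi_\delta$ of bounded degree with $g-\pi_\delta=O(\delta^\kappa)$ on $\Lambda\cap B(x,\delta)$. Since $x$ is a density point, $\pi_\delta-\pi_{\delta/2}=O(\delta^\kappa)$ on the whole ball. Summing over dyadic scales shows that $g|_\Lambda$ has a Taylor expansion of order $\kappa-1$ at $x$. By [LT], $V$ therefore agrees with a $C^{\kappa-1}$ subbundle outside a set of arbitrarily small measure.

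The $k$-jets of sections of $V$ thus form an invariant subbundle $J^kV\subset J^kE$ with the same property. At a.e. point $y$ of a set $\Lambda$ on which it agrees with a $C^\kappa$ subbundle, each of its vectors extends to a polynomial section that is $O(\delta^\kappa)$-close to $J^kV$ on $\Lambda\cap B(y,\delta)$. Lemma 3.3, with $\kappa$ large and $\delta\to0$, gives $J^kV=(J^kV)^u=(J^kV)^s$. The last assertion holds a.e. on a leaf by (P2), and hence everywhere on it. ∎

### 3.4. Leaves crossing a hypersurface

Let $\Sigma$ be a section around $x_0$. Let $J=\{\Phi=0\}$ be an analytic hypersurface through $x_0$ with $Q(X_\Phi)<0$, and define $\nu$ on $J$ by $d\mu=d\Phi\,d\nu$.

Let $\mathbf e$ be the $\delta q$-component of $X_\Phi(x_0)$. For every $B\ge0$,
$$|d\Phi(\mathbf e,B\mathbf e)|=\langle\mathbf e,B\mathbf e\rangle-Q(X_\Phi)>0 .$$
A front meets $\Sigma$ in a graph of bounded slope over the position hyperplane, which we take orthogonal to the velocity at $x_0$. Call *arcs* the maximal curves of this graph that lie over lines parallel to $\mathbf e$. If $\Sigma$ is small, they are parametrized by $h=\Phi$ with bounded speed.

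We use two kinds of families of fronts. The family $\mathcal W_\infty$ consists of the unstable leaves, and $\mathcal W_m$ consists of the fronts that were flat $m$ collisions earlier. In each case the arcs $\alpha$ partition $\Sigma$ mod $0$, and $d\mu=\varrho_\alpha(h)\,dh\,d\alpha$.

For a point of $\Sigma$, let $t_k<0$ be the times of its past collisions; for $\mathcal W_m$ we count only the last $m$. Let $p_k$ and $g_k$ be the values of $p$ and $\sqrt Q$ just after $t_k$. Put
$$\varpi_k=\sup\big[p_k(\xi)+(1+|t_k|)^{1/2}g_k(\xi)\big],$$
where the supremum is over Jacobi fields of the front with $p(\xi)=1$ at time $0$. By (2.2), $\varpi_k$ is bounded.

**Lemma 3.6.** *There is $f\in L^1(\mu)$ such that $|\partial_h\log\varrho|\le C+C\sum_kf_k\varpi_k$, where $f_k$ is the value of $f$ at the $k$-th past collision.*

*Proof.* At a collision point $q$, let $z(q)$ be the minimum of $1$ and the distance to the other cylinders. Put
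$$f=\gamma^{-3/2}\,|Pv|^{-1}z(q)^{-1/2}.$$
On collisions, $\mu$ is proportional to $\gamma\,dq\,dv$. Since $d\ge2$ and the edges are transversal intersections, $f$ is integrable.

The previous flight has length at least $z$. So (2.3) gives, with $g=\sqrt{Q^+}$,
$$|\delta\mathbf n|\le Cg\gamma^{-1/2},\qquad|\delta v^-|\le gz^{-1/2},\qquad|\delta t|\le\frac{p+R|\delta\mathbf n|}{|Pv|}.\tag{3.2}$$

Consider the cubic form $\mathcal C(\xi)=D^3\Theta(\delta q,\delta q,\delta q)$. Along a curve in the graph of $\nabla\Theta$ it equals $\langle q',v''\rangle-\langle v',q''\rangle$, so it is constant in free flight.

At a collision, $\Theta^+-\Theta^-$ vanishes on the boundary of the cylinder and has gradient $2\gamma\mathbf n$ there. Differentiate three times along the boundary geodesic with velocity $a$. Its acceleration is $-R|\delta\mathbf n|^2\mathbf n$, and its third derivative is tangent to the boundary. Using $D^3\Theta(v,\cdot,\cdot)=-B^2$, we find the jump
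$$\Delta\mathcal C=3R|\delta\mathbf n|^2\langle\delta v^+-\delta v^-,\mathbf n\rangle+3\,\delta t\,\big(|\delta v^+|^2-|\delta v^-|^2\big).$$
Polarizing and using (2.3) and (3.2), we get
$$|\Delta\mathcal C_k(\xi,\eta,\eta)|\le Cf_k\big[(p_k+g_k)(\xi)\,g_k(\eta)^2+g_k(\xi)\,g_k(\eta)\,p_k(\eta)\big].\tag{3.3}$$

The logarithm of the conditional density on a front is continuous at collisions and has time derivative $-\operatorname{tr}B$. Hence its derivative along $\xi$ at time $0$ is
$$-\int\operatorname{tr}\mathcal C_t(\xi,\cdot,\cdot)\,dt+\sum_k\delta t_k\,(\operatorname{tr}B_k^+-\operatorname{tr}B_k^-),\qquad\mathcal C_t=\sum_{t_k<t}\Delta\mathcal C_k .\tag{3.4}$$
There is no initial term. For $\mathcal W_m$ it is zero, and for $\mathcal W_\infty$ it tends to zero along returns to a Pesin set. The jump of $\operatorname{tr}B$ is at most $C/\gamma$, so the $k$-th term of the sum is at most $Cf_k\varpi_k$.

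To bound the integral, fix $k$. Let $Y_t$ send $\delta q$ at time $t_k^+$ to $\delta q$ at time $t$, and put $\Gamma=\int_{t_k}^0(Y_t^\top Y_t)^{-1}dt$. If the Jacobi fields $\eta_i^t$ have orthonormal $\delta q$-components at time $t$, then
$$\int_{t_k}^0\sum_ip_k(\eta_i^t)^2dt=\operatorname{tr}\Gamma\le n|t_k|,\qquad\int_{t_k}^0\sum_ig_k(\eta_i^t)^2dt=\operatorname{tr}(B_k^+\Gamma)\le n .$$
For the last inequality, note that $Y_t\int_t^0(Y^\top Y)^{-1}$ solves the Jacobi equation and vanishes at time $0$. So $Q\le0$ on it at time $t_k^+$, which reads $\Gamma B_k^+\Gamma\le\Gamma$.

By (3.3) and Cauchy–Schwarz, $\Delta\mathcal C_k$ contributes at most $Cf_k\varpi_k$ to the integral in (3.4). Finally, $\varrho$ is the density on the front multiplied by a smooth positive function of $q$, $v$ and $B$. The derivative of that factor is controlled by $\mathcal C_0$, which (3.3) also bounds. ∎

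**Proposition 3.7.** *If $\Sigma$ is small enough, the following hold.*

*(a) The past orbit of $\nu$-a.e. point of $J$ returns to $\Sigma$.*

*(b) Suppose that $x_0$ is the endpoint of a sufficient segment. Then $\nu$-a.e. $z\in J$ is an interior point of an arc of $\mathcal W_\infty$. On the union of these arcs, $d\mu=\varrho_z(h)\,dh\,d\nu(z)$ with $\varrho_z(0)=1$.*

*Proof.* The *mass* of a family of arcs at level $h$ is $\int\varrho_\alpha(h)\,d\alpha$. Follow a family from one level to another, away from $\partial\Sigma$. Mass can be lost through the variation of $\varrho$, and because arcs end.

Suppose that some arcs end at points whose past contains an event $\{\Psi=0\}$. By (2.4), the flow carries their last stretches of length $\varepsilon$ into $\{|\Psi|\le(p+o(1))\varepsilon\}$, and it preserves volume. Letting $\varepsilon\to0$ shows that the lost mass is at most $2\int p\,d\nu_{\rm ev}$, where $\nu_{\rm ev}=d\mu/d\Psi$. The measure $\nu_{\rm ev}$ is finite modulo the lattice, because the lines within $\varepsilon$ of an event have measure $O(\varepsilon)$.

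By the same argument, endpoints in sets of codimension two carry no mass. This covers the only other way in which a finite part of the past can degenerate: a collision escapes to infinity, which forces $Pv=0$.

For $Y\subset\Sigma$, let $\mathfrak l_i(Y)$ be the $(f\mu+\nu_{\rm ev})$-measure of the collisions and events whose $(i+1)$-st subsequent visit to $\Sigma$ lies in $Y$. These measures are uniformly bounded. Past events define hypersurfaces with $Q(X)>0$, which are transverse to $J$. Hence $\mathfrak l_i(J)=0$, and $\nu$-a.e. point of $J$ has no past event. Almost every point of $J$ also has infinitely many past collisions, since the exceptions lie in hypersurfaces with $Q(X)\ge0$.

(a) Suppose that no point of a compact set $J_1\subset J$ with $\nu(J_1)>0$ returns. Take an open set $\Sigma'\Subset\Sigma$ containing $J_1$. Follow the arcs of $\mathcal W_m$ from $J_1$ up to a small level $h$. Their initial mass is $\nu(J_1)$.

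Fronts are not expanded backwards, and their slope is bounded near $\Sigma$. So no point of these arcs has visited $\Sigma'$ during its last $m$ flights. By Lemma 3.6, the loss is at most $C(\mu+\mathfrak l_0)\{|\Phi|\le h\}$, where $\mathfrak l_0$ now refers to $\Sigma'$. For small $h$ this is less than $\nu(J_1)/2$, uniformly in $m$. The arcs therefore fill a set of measure at least $h\nu(J_1)/2$ for every $m$. This contradicts Poincaré recurrence.

(b) We count visits to $\Sigma$, as in the tail bound of [SC, KSS]. By (2.2) and (2.3), the increment of $Q$ along a sufficient segment is a positive definite form. So, for Jacobi fields of a front, $p^2\le CQ$ at each visit, and $Q$ decreases backwards by a definite factor after a bounded number of visits. Thus $p^2$ and $Q$ are at most $C\theta_1^i$ before the $i$-th past visit, for some $\theta_1<1$.

If the time between the $j$-th and $(j+1)$-st past visits is $\tau$, then (2.2) gives $\tau Q\le C\theta_1^j$ at the earlier of the two. Summing over $j$, we get $|t|Q\le C(i+1)\theta_1^i$ between the $i$-th and $(i+1)$-st past visits. Hence $\varpi_k\le C\theta_2^i$ there, for some $\theta_2<1$.

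These estimates persist on a slightly larger section, so the backward images of a typical arc shrink. One of them lies well inside a local unstable disc. Therefore the arc can end only in the ways already considered.

The total loss in the slab $\{|\Phi|\le h\}$ is at most a constant times its measure for $\mu+\sum\theta_2^i\mathfrak l_i$. This tends to $0$ with $h$. For a.e. $h$, the arcs cover almost all of the level $h$. So the measure that they induce on $J$ is at least $\nu$. It is at most $\nu$, as one sees by comparing the volumes of thin slabs. ∎

In case (b), let $F$ be a measurable function that is continuous along almost every arc, and call its restriction $F_0$ to $J$ its *trace*. Take coordinates $(h,z)$ with $h=\Phi$. The theorems of Lusin and Egorov give
$$F(h,z)-F_0(z)\to0\ \text{ in normalized measure on }\{0<\pm h<h_0\},\ \text{ as }h_0\to0.\tag{3.5}$$
By (2.4) and (H2), this applies just before almost every singular collision. With time reversed, it applies to stable leaves just after the collision.

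### 3.5. Saturated sets

The next proposition does not follow from ergodicity, because a saturated set need not be invariant. Its proof uses an idea of Simányi [S3]: an insufficient hypersurface can return only onto itself.

**Proposition 3.8.** *Let $\Omega\subset\mathcal P\setminus\mathcal Z$ be open and connected. Every saturated subset of $\Omega$ is null or conull.*

*Proof.* Let $Y$ be saturated. Let $F$ be the closed set of points near which $Y$ is neither null nor conull, and suppose that $F\ne\emptyset$. By (H3) and (H4), $F$ is covered by a slim set and countably many compact pieces of semialgebraic hypersurfaces.

By Baire's theorem, a nonempty relatively open part of $F$ lies in one closed set of this cover. The null set $F$ must disconnect every small ball centered on it. So it coincides locally with a hypersurface $J$, and $Y$ is conull on one side of $J$ and null on the other. Since $Y$ is locally flow-invariant, we may regard $J$ as a hypersurface of $\mathcal M$.

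If singular points had positive measure in $J$, an open piece of $J$ would flow to a hypersurface of singular collisions. Typical leaves would then cross $J$, by Proposition 3.7(b), contradicting saturation. So regular points are residual and of full measure in $J$. By (H3) they are not sufficient.

By (H4), some regular point of $J$ has a rich segment. After shrinking $J$, we may assume that all nearby regular insufficient points lie on $J$. Transport $J$ and its Hamiltonian vector $X$ along the rich segment. There are two cases.

*Case 1: $Q(X)\ne0$ somewhere.* Reversing time if necessary, we may assume that $Q(X)<0$ on $J$ in a small section $\Sigma$. By Proposition 3.7(a), a.e. point of $J$ returns to $\Sigma$ in the past. Being insufficient, it returns to $J$.

At a.e. point, the first return map therefore sends $J$ locally into $J$ and multiplies $X$ by a scalar $\lambda$. By (2.2), $|\lambda|\ge\lambda_0>1$ if $\Sigma$ is small. The return map preserves volume, so it multiplies $\nu$ by $|\lambda|$. This is impossible for an injective map of a finite measure space.

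*Case 2: $Q(X)\equiv0$.* Then $\delta v(X)\equiv0$. On each flight, the image of $J$ is defined by a condition on $v$ alone. Let $Z_k\subset S^n$ be the Zariski closure of the corresponding hypersurface of velocities.

Fix the incoming velocity $v$ at a collision of the pair $i,j$, and vary the position. The outgoing velocity fills an open part of the orbit $\mathrm{SO}(L_{ij})v$. Hence $\mathrm{SO}(L_{ij})Z_k\subset Z_{k+1}$, and the same holds with $k$ and $k+1$ exchanged. So all the $Z_k$ coincide and are invariant under all these groups. The collision graph is connected, so these groups generate a transitive action on $S^n$ [SS2]. This is again a contradiction. ∎

### 3.6. Grazing collisions

Fix a cylinder $C$. Put $w=Pv$, and let $b=|(Pq-c)\wedge w|/|w|$ be the impact parameter. For $0<b<R$ define
$$G=2|w|\int_b^R\arccos(\beta/R)\,d\beta .$$
This is a function of the commuting Hamiltonians $|w|$ and $b|w|$, with partial derivatives $2\sqrt{R^2-b^2}$ and $-2\arccos(b/R)$. In time one, the first flow moves the entry point of the line in $C$ to its exit point. The second rotates the exit point back to the entry point, and turns the velocity into the reflected one. So the reflection $\sigma$ in $C$, as a map of $\mathcal M$, is the time-one map of $G$.

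Write $G=\frac23k^{3/2}$. The function $k$ extends analytically to $\{w\ne0,\ b>0\}$, with a simple zero at $b=R$. For $b>R$,
$$\tfrac23(-k)^{3/2}=2|w|\int_R^b\operatorname{arccosh}(\beta/R)\,d\beta .\tag{3.6}$$
Near a tangent line, take analytic Darboux coordinates $(k,\vartheta,z)$ with $X_k=\partial_\vartheta$. Then
$$\sigma(k,\vartheta,z)=(k,\vartheta+\sqrt k,z).$$
This is the glancing normal form of Melrose [M]. What matters here is that $k$ is analytic and globally defined.

Let $V$ be a bi-analytic invariant subbundle of the bundle of a representation. For a function $H$, let $\mathcal L_HV\in\operatorname{Hom}(V,E/V)$ be the Lie derivative of $V$ along $X_H$, which is defined by Proposition 3.5. It is linear in the $2$-jet of $H$, and
$$\mathcal L_{\phi(k)}V=\phi'(k)\,\mathcal L_kV+\phi''(k)\,N_kV .$$
Up to sign, $N_kV$ is the action on $V$, modulo $V$, of the infinitesimal transvection $X_k\otimes dk$. Put
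$$I_C=2k\,\mathcal L_kV+N_kV .$$

**Proposition 3.9.** *Assume $n\ge2$. For every cylinder $C$, we have $I_C=0$ almost everywhere on $\mathcal P$.*

*Proof.* Permutations of the balls and lattice translations act transitively on the cylinders. So each cylinder contains a face of $\partial\mathcal Q$. By (H2), some orbit tangent to this face has a sufficient past and a sufficient future.

Take sections just before and just after the tangency, identified with the same open subset of $\mathcal M$. Let $V^-$ and $V^+$ be the restrictions of $V$ to them. Invariance means that
$$V^+=V^-\ \text{ on }\{k<0\},\qquad V^+=\sigma_*V^-\ \text{ on }\{k>0\}.\tag{3.7}$$
By Propositions 3.5 and 3.7(b), all jets of $V^-$ have traces on $\{k=0\}$ along unstable leaves. Those of $V^+$ have traces along stable leaves. At a.e. tangent line, these traces define formal subbundles $\widehat V^\pm$.

Put $\varepsilon=\sqrt k$. The action of $D\sigma=\mathrm{Id}+(2\varepsilon)^{-1}\partial_\vartheta\otimes dk$ on $E$ is polynomial in $1/\varepsilon$. Write the second identity of (3.7) in Grassmannian coordinates, clear denominators, and differentiate any number of times in $(\varepsilon,\vartheta,z)$. We obtain polynomial identities in $\varepsilon$, the jets of $V^-$ at $y$, and the jets of $V^+$ at $\sigma y$.

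The map $\sigma$ preserves volume and $k$, and it tends to the identity as $k\to0$. So (3.5) carries these identities to the traces. The first identity of (3.7) is treated in the same way. Hence $\widehat V^+=\widehat V^-=:\widehat V$, and $\sigma$ preserves $\widehat V$ over the ring $\mathbb C[[\varepsilon,\vartheta,z]][\varepsilon^{-1}]$.

Let $\psi$ be a formal section of $\widehat V$, and let $\eta$ be one of its annihilator. Let $\sigma^t$ be the flow $\vartheta\mapsto\vartheta+t\varepsilon$ of $G$. Each coefficient of the series $\langle\eta,(\sigma^t)^*\psi\rangle$ is a polynomial in $t$. It vanishes at all positive integers, so it vanishes identically. Differentiating at $t=0$ gives $\mathcal L_G\widehat V=0$. In other words, $I_C$ vanishes to infinite order at the tangent line.

By Proposition 3.5, $I_C$ is analytic along the unstable arc through this line, so it vanishes on the arc. By Proposition 3.7(b), $\{I_C=0\}$ has positive measure. This set is saturated, again by analyticity along leaves. It remains to apply Proposition 3.8 on the domain of $k$.

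* If $d\ge3$, we remove from $\mathcal P$ the set $\{(Pq-c)\wedge w=0\}$, which has codimension at least two. The rest is connected by (2.1).
* If in addition $N=2$, we also remove $\mathcal Z$. The set $\mathcal P\setminus\mathcal Z$ is connected: all positions are allowed for a generic $v$, and all velocities are allowed at a generic $q$ close to a cylinder.
* If $d=2$, then $N\ge3$, and the domain is the union of the two sets $\{\pm(Pq-c)\wedge w>0\}$. Each is a bundle of hemispheres over $\mathcal Q$, so it is connected. Each contains tangent orbits. ∎

### 3.7. Proof of Theorem A

Suppose that some exponent is multiple, so that $n\ge2$. By Propositions 3.2 and 3.4, the bundle $E$ of some irreducible representation has a bi-analytic invariant subbundle $V$ with $0\ne V\ne E$. Fix a typical $(q,v)\in\mathcal P$. By Proposition 3.9, $I_C=0$ at $(q,v)$ for all cylinders $C$ at once.

Fix a pair $i,j$, and let the center $c$ range over all of $L_{ij}$. Then $I_C$ becomes an analytic function $I(c)$, defined off the axis $Pq+\mathbb Rw$ and vanishing on a lattice. Consider a line $c=ta$ through a lattice point $a\ne0$. By (3.6), for large $|t|$ the function $I(ta)$ is a nonzero multiple of $F_1(t)+F_2(t)\log|t|$, where $F_1$ and $F_2$ are convergent Puiseux series at infinity. It vanishes at all large integers, so it vanishes for all large $|t|$. The line meets the axis at most once, so $I$ vanishes along it. Such lines are dense, and therefore $I\equiv0$.

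Now take $c=P(q+tv)-R\mathbf n$, where $t\in\mathbb R$ and $\mathbf n\in L_{ij}\cap v^\perp$ is a unit vector. The corresponding cylinder is tangent to our line at time $t$. So $k=0$, and $N_kV=0$. Identify the symplectic Lie algebra with the symmetric square of the tangent space of $\mathcal M$. By (2.4), the stabilizer $\mathfrak h$ of $V(q,v)$ contains $X^2$ for every $X$ in the set
$$\mathcal X=\{(t\mathbf n,-\mathbf n):\ t\in\mathbb R,\ \ 0\ne\mathbf n\in L_{ij}\cap v^\perp,\ \ i<j\}.$$

The set $\mathcal X$ spans the tangent space. Indeed, if $y\in\mathbb E$ is orthogonal to all the spaces $L_{ij}\cap v^\perp$, then $y_i-y_j=c_{ij}(v_i-v_j)$ for some scalars $c_{ij}$. No three of the velocities are collinear, so all the $c_{ij}$ are equal and $y\in\mathbb Rv$.

Join two vectors of $\mathcal X$ when their symplectic product $\pm(t-t')\langle\mathbf n,\mathbf n'\rangle$ is nonzero. The vectors of one pair form a connected set. Two pairs $i,j$ and $j,l$ are joined unless the hyperplanes $(v_i-v_j)^\perp$ and $(v_j-v_l)^\perp$ of $\mathbb R^d$ are mutually orthogonal subspaces, which is not the case for typical $v$. So the graph is connected.

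We finish with the usual argument for transvections. If $X$ and $Y$ are joined, then $[X^2,Y^2]$ is a nonzero multiple of $XY$, so $XY\in\mathfrak h$. If $XY\in\mathfrak h$ and $Y$ is joined to $Z$, then $[XY,Z^2]$ is a nonzero multiple of $XZ$ plus a multiple of $YZ$, so $XZ\in\mathfrak h$. By connectedness, $\mathfrak h$ contains all products of elements of $\mathcal X$. It is therefore the whole symplectic Lie algebra. This contradicts the irreducibility of $E$, and Theorem A follows. ∎

## References

[AS] A. Al Dowais, L. Stoyanov, *Some open billiards with distinct top Lyapunov exponents*, arXiv:2610.03004.

[AV] A. Avila, M. Viana, *Simplicity of Lyapunov spectra: proof of the Zorich–Kontsevich conjecture*, Acta Math. 198 (2007).

[BBCMVX] M. Bessa, J. Bochi, M. Cambrainha, C. Matheus, P. Varandas, D. Xu, *Positivity of the top Lyapunov exponent for cocycles on semisimple Lie groups over hyperbolic bases*, Bull. Braz. Math. Soc. 49 (2018).

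[BCST] P. Bálint, N. Chernov, D. Szász, I. P. Tóth, *Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem*, Ann. Henri Poincaré 3 (2002).

[BV] C. Bonatti, M. Viana, *Lyapunov exponents with multiplicity 1 for deterministic products of matrices*, Ergodic Theory Dynam. Systems 24 (2004).

[dlL] R. de la Llave, *Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems*, Comm. Math. Phys. 150 (1992).

[EFPZ] J.-P. Eckmann, C. Forster, H. A. Posch, E. Zabey, *Lyapunov modes in hard-disk systems*, J. Stat. Phys. 118 (2005).

[GM] I. Ya. Gol'dsheid, G. A. Margulis, *Lyapunov indices of a product of random matrices*, Russian Math. Surveys 44 (1989).

[GR] Y. Guivarc'h, A. Raugi, *Frontière de Furstenberg, propriétés de contraction et théorèmes de convergence*, Z. Wahrsch. Verw. Gebiete 69 (1985).

[J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

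[KS] A. Katok, J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222 (1986).

[KSS] A. Krámli, N. Simányi, D. Szász, *A "transversal" fundamental theorem for semi-dispersing billiards*, Comm. Math. Phys. 129 (1990); erratum, 138 (1991).

[L] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).

[LL] Z. Lian, K. Lu, *Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space*, Mem. Amer. Math. Soc. 206 (2010).

[LT] F.-C. Liu, W.-S. Tai, *Approximate Taylor polynomials and differentiation of functions*, Topol. Methods Nonlinear Anal. 3 (1994).

[M] R. Melrose, *Equivalence of glancing hypersurfaces*, Invent. Math. 37 (1976).

[PH] H. A. Posch, R. Hirschl, *Simulation of billiards and of hard body fluids*, in Hard Ball Systems and the Lorentz Gas, Springer (2000).

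[R] D. Ruelle, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979).

[S1] N. Simányi, *The K-property of N billiard balls I*, Invent. Math. 108 (1992).

[S2] N. Simányi, *The complete hyperbolicity of cylindric billiards*, Ergodic Theory Dynam. Systems 22 (2002).

[S3] N. Simányi, *Conditional proof of the Boltzmann–Sinai ergodic hypothesis*, Invent. Math. 177 (2009).

[S4] N. Simányi, *Singularities and non-hyperbolic manifolds do not coincide*, Nonlinearity 26 (2013).

[SC] Ya. G. Sinai, N. I. Chernov, *Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls*, Russian Math. Surveys 42 (1987).

[SS1] N. Simányi, D. Szász, *Hard ball systems are completely hyperbolic*, Ann. of Math. 149 (1999).

[SS2] N. Simányi, D. Szász, *Non-integrability of cylindric billiards and transitive Lie group actions*, Ergodic Theory Dynam. Systems 20 (2000).

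[V] M. Viana, *Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents*, Ann. of Math. 167 (2008).

[WB] A. S. de Wijn, H. van Beijeren, *Goldstone modes in Lyapunov spectra of hard sphere systems*, Phys. Rev. E 70 (2004).

[Z] R. J. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser (1984).
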